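\documentclass[12pt,a4paper]{article}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\def\Pb{\mathbf{P}}
\def\Qb{\mathbf{Q}}
\def\Rb{\mathbf{R}}
\def\Ex{\mathbf{E}}
\def\RR{\mathbb{R}}
\def\II{\mathbb{I}}
\def\JJ{\mathbb{J}}
\def\XX{\mathbb{X}}
\def\KK{\mathsf{K}}
\def\KL{{\rm KL}}
\def\mm{{\rm mmse}}
\def\tr{\mathop{\rm tr}}
\def\dist{{\rm dist}}

\begin{document}
\title{On Optimality of Multi-Step Estimator-Processes with Limited Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In fixed dimension, one-step corrections give on-line estimators which are
asymptotically as good as the MLE. We find exactly what on-line estimation
loses when the dimension $d$ and the sample size grow proportionally. The
model is regression with Gaussian design and an arbitrary dependence of the
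response on the linear predictor. We prove that the smallest asymptotic
error among all procedures that read the data once and store $o(d^2)$ bits is
given by a scalar differential equation. A multi-step estimator-process with
$O(d\ln d)$ bits attains this error at all times simultaneously. We also show
that, with $o(d^2)$ bits, asymptotically at most half a nat of information
about the parameter can be retained per observation. The examples include
linear regression, binary responses and phase retrieval.
\end{abstract}

\section{Introduction}

Suppose that a parameter $\vartheta\in\RR^d$ has to be estimated from
independent observations $(X_j,Y_j)$, $1\le j\le n$, where
\begin{equation}\label{model}
X_j\sim{\cal N}(0,\JJ),\qquad Y_j\sim\KK(\cdot\,|\,\vartheta^*X_j).
\end{equation}
Here $\JJ$ is the unit matrix, $*$ denotes transposition, and $\KK$ is a known
Markov kernel from $\RR$ to a standard Borel space. The response can be a
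number, a binary label, or a trajectory on $[0,1]$ of a diffusion process
whose drift depends on $\vartheta^*X_j$. We want an {\it estimator-process}
$\bar\vartheta_j$, $1\le j\le n$, which is updated as the data arrive and does
not return to past observations.

For regular models of fixed dimension this requirement costs nothing to first
order. Efficient recursive procedures are given in \cite{NH73} and
\cite{PJ92}. Another approach rests on Le Cam's one-step estimator
\cite{LC56}, which adds a normalized score to a preliminary estimator.
Kamatani and Uchida \cite{KU15} iterate such corrections for sampled
diffusions. Kutoyants \cite{Kut15} turns them into one-step and two-step
MLE-processes for ergodic diffusions, proves that these are asymptotically
efficient, and points out that the construction extends to other models,
including independent observations.

The computational advantage of such processes matters most when $d$ is large.
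A score vector consists of $d$ numbers. The empirical information matrix, or
a sample of size $n=\alpha d$, consists of about $d^2$ numbers. Two questions
arise. How much accuracy must be lost if we cannot store that much? Can some
other use of the memory do better than one-step corrections?

We answer both questions for the model \eqref{model}. Let the coordinates of
$\sqrt d\,\vartheta$ be independent copies of a random variable $\xi$ with
$\Ex\xi^2=1$. Denote by $\mm(\gamma)$ the least mean square error in
estimating $\xi$ from $\sqrt\gamma\,\xi+\zeta$, where $\zeta\sim{\cal N}(0,1)$.
Denote by $\II(\rho)$ the Fisher information of the smoothed family
$w\mapsto\Ex\,\KK(\cdot\,|\,w+\sqrt\rho\,\zeta)$, averaged over
$w\sim{\cal N}(0,1-\rho)$. Put
\begin{equation}\label{ode}
\frac{{\rm d}\gamma_t}{{\rm d}t}=\II\bigl(\mm(\gamma_t)\bigr),\qquad
\gamma_0=0,\qquad \rho_t=\mm(\gamma_t).
\end{equation}
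Our main result (Theorem \ref{T2}) says that, under a mild condition on
$\xi$, {\it every} on-line procedure with $o(d^2)$ bits of memory satisfies
$$
\bigl|\bar\vartheta_{\lfloor\alpha d\rfloor}-\vartheta\bigr|^2\ge\rho_\alpha-o(1)
$$
with probability tending to one. There is no restriction on the form of the
procedure or on its computing time, and no condition on $\KK$. A multi-step
process with $O(d\ln d)$ bits attains the bound (Theorem \ref{T3}). Hence
enlarging the memory from this size to any $o(d^2)$ gives no gain.

Equation \eqref{ode} is known as the learning curve of particular algorithms.
Kinouchi and Caticha \cite{KC92} obtained it for the perceptron by optimizing
over a class of updates. Opper \cite{Op96} studied Bayesian on-line updates
for general models, and Manoel, Krzakala, Tramel and Zdeborov\'a \cite{MKTZ}
treated product priors and mini-batches. The procedure of Theorem \ref{T3} is
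a version of these algorithms. Our contribution is the converse, that no
procedure with subquadratic memory is better. The optimal error without
restriction on the memory was found by Barbier et al.\ \cite{BKMMZ}. Exact
lower bounds within the class of first order methods are due to Celentano,
Montanari and Wu \cite{CMW20}.

Lower bounds for arbitrary procedures with limited memory were obtained by
Steinhardt and Duchi \cite{SD15} for sparse regression and by Raz \cite{Raz}
for parity learning. For almost noiseless linear regression, Sharan, Sidford
and Valiant \cite{SSV19} proved that accuracy $\epsilon$ with $d^2/4$ bits
requires at least of order $d\ln\ln(1/\epsilon)$ observations, whereas
gradient methods use $d\ln(1/\epsilon)$. We also recall, but have not been
able to check, an announcement in 2026 by OpenAI of a lower bound of the order
$d\ln(1/\epsilon)$ for the noiseless model, with posterior copies and
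localization among its tools. We claim no priority for that order or for the
use of those tools. The bounds just listed concern orders of magnitude.
Theorem \ref{T1} gives the sharp constant in the noiseless linear problem. To
our knowledge, Theorem \ref{T2} is the first result that identifies the exact
error in the models \eqref{model} under a constraint on memory alone.

The proof shows that a one-step statistic is approximately sufficient among
short summaries. Given this statistic for a block of observations, any
$o(d^2)$ bits computed from the block contain almost no further information
about $\vartheta$. Thus the whole procedure can be imitated by someone who
only sees $\vartheta$ in Gaussian noise.

\section{Auxiliary results}

All limits are taken as $d\to\infty$. The kernel $\KK$ and the law of $\xi$ do
not depend on $d$, and $\vartheta$ is independent of the $X_j$.

\medskip
Condition ${\cal A}$. {\it We have $\vartheta=d^{-1/2}(\xi_1,\ldots,\xi_d)$,
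where the $\xi_i$ are independent copies of $\xi$. Moreover, $\Ex\xi^2=1$,
$\Ex\xi^4<\infty$, and the law of $\xi$ has a nonzero absolutely continuous
component.}
\medskip

Gaussian and sparse Bernoulli--Gaussian priors satisfy this condition. It
allows us to write the law of $\xi$ as $p\mu'+(1-p)\mu''$, where $p>0$ and
$\mu'$ has bounded density and bounded support.

An {\it on-line procedure with memory $s$} is a sequence of states
$M_j\in\{0,1\}^s$. The state $M_0$ is fixed, and $M_j$ is drawn from an
arbitrary Markov kernel $q_j(\cdot\,|\,M_{j-1},X_j,Y_j)$. The estimator
$\bar\vartheta_j$ is a function of $j$ and $M_j$. Our bounds are uniform over
procedures, so they remain true if a random seed common to all steps is
allowed.

We write $H$, $I$ and $\KL$ for entropy, mutual information and
Kullback--Leibler divergence, all in nats, and $B(c,r)$ for the closed ball
in $\RR^d$. The letter $Z$ denotes a standard Gaussian vector independent of
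$\vartheta$.

Let $g,\zeta$ be independent ${\cal N}(0,1)$ variables. For $b\ge0$ and $r>0$
put
$$
\Psi(b,r)=\Ex\bigl(\Ex[\zeta\,|\,g,Y]\bigr)^2,\qquad
Y\sim\KK(\cdot\,|\,bg+r\zeta).
$$
The score of the smoothed family is $\rho^{-1/2}\Ex[\zeta\,|\,w,Y]$.
Accordingly, the functions in \eqref{ode} are
$$
\II(\rho)=\rho^{-1}\Psi\bigl(\sqrt{1-\rho},\sqrt\rho\bigr),\quad 0<\rho\le1,
\qquad F(\gamma)=\II\bigl(\mm(\gamma)\bigr).
$$

\begin{lemma}\label{L1}
Let condition ${\cal A}$ hold.
\begin{enumerate}
\item The function $\Psi$ is continuous, $\II$ is nonincreasing, and $\mm$ is
positive and Lipschitz. The function $F$ is nondecreasing and locally
Lipschitz, and $F(\gamma)\le C(1+\gamma)$. In particular, \eqref{ode} has a
unique solution on $[0,\infty)$.
\item For any $\nu>0$ and $\gamma_*<\infty$ there is $c_*>0$ such that, for all
$\gamma\le\gamma_*$, every randomized estimator $\hat\vartheta$ based on
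$\sqrt{d\gamma}\,\vartheta+Z$ satisfies
$$
\Pb\bigl(|\hat\vartheta-\vartheta|^2\le\mm(\gamma)-\nu\bigr)\le e^{-c_*d}.
$$
\end{enumerate}
\end{lemma}

{\bf Proof.} We have $\Psi=\sup_\varphi\Ex(2\zeta\varphi-\varphi^2)$, where
$\varphi=\varphi(g,Y)$. The restriction $|\varphi|\le A$ changes the supremum
by at most $\Ex(|\zeta|-A)_+^2$. For such $\varphi$ the expectations are
equicontinuous in $(b,r)$. Indeed, with $z=bg+r\zeta$, the density of $(g,z)$
multiplied by $1+|g|+|z|$ is continuous in $L^1$. Hence $\Psi$ is continuous.

Let $W$ be a Wiener process, $Y\sim\KK(\cdot\,|\,W_1)$, and
$$
\sigma_\rho=\rho^{-1}\Ex[W_1-W_{1-\rho}\,|\,W_{1-\rho},Y],
$$
so that $\II(\rho)=\Ex\sigma_\rho^2$. For $\rho'<\rho$, the Markov property and
the formula for the mean of a Brownian bridge give
$\sigma_\rho=\Ex[\sigma_{\rho'}\,|\,W_{1-\rho},Y]$. Thus $\II$ is nonincreasing
and $F$ is nondecreasing.

For an observation in Gaussian noise, the derivative of the least mean square
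error with respect to $\gamma$ is minus the expected squared posterior
variance \cite{GWSV}. Its absolute value is therefore at most the fourth
moment of the signal. This applies to $\mm$. It also applies, conditionally
on $Y$, to the error ${\sf v}(\gamma)$ in estimating $W_1$ from $Y$ and
$\sqrt\gamma\,W_1+\zeta$. Since $\rho\,\II(\rho)=1-{\sf v}(1/\rho-1)/\rho$, the
function $\II$ is locally Lipschitz on $(0,1]$.

Revealing whether $\xi$ was drawn from $\mu'$ can only decrease the error.
Under $\mu'$, the conditional differential entropy of $\xi$ given
$\sqrt\gamma\,\xi+\zeta$ is at least $-C-\frac12\ln(1+\gamma)$. Hence
$\mm(\gamma)\ge c/(1+\gamma)$. As $\II(\rho)\le1/\rho$, the first assertion
follows.

For the second, the coordinates are independent under the posterior. For
$\lambda>0$ this gives
$\Ex e^{-\lambda d|\hat\vartheta-\vartheta|^2}\le(1-\lambda m_\lambda)^d$, where
$$
m_\lambda=\Ex\inf_x\Ex\Bigl[\lambda^{-1}\bigl(1-e^{-\lambda(\xi-x)^2}\bigr)
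\,\Big|\,\sqrt\gamma\,\xi+\zeta\Bigr].
$$
The functions of $x$ under the infimum are continuous on $[-\infty,\infty]$
and increase as $\lambda\downarrow0$. So $m_\lambda\uparrow\mm(\gamma)$, and
Markov's inequality proves the bound for each $\gamma$. Uniformity follows by
rounding $\gamma$ up to a fine finite grid, because an observation with smaller
$\gamma$ can be produced by adding noise. \hfill$\square$

\medskip
We call a probability measure $\mu$ {\it $m$-spread in $B(c,r)$} if it is
carried by this ball and
$$
\mu\bigl(B(c',r')\bigr)\le(r'/r)^m\qquad\hbox{for all }c'\in\RR^d,\ r'>0.
$$
This is a Frostman condition with constant one. The next lemma is a Euclidean
analogue of the density-restoring partitions used in communication complexity
\cite{GPW17}.

\begin{lemma}\label{L2}
Let $\mu$ be a probability measure on a ball of radius $r_0$. Suppose that
$\mu(B(c,r))\le C_\mu r^{d_0}$ for all balls, where $d_0>m$. Then, up to a null
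set, there is an at most countable partition into sets $E_i$ of masses $p_i>0$
such that $\mu(\cdot\,|\,E_i)$ is $m$-spread in a ball of radius $r_i\le r_0$,
and
\begin{align}
\sum_ip_i\ln\frac1{p_i}&\le1+m\sum_ip_i\ln\frac{r_0}{r_i},\label{part1}\\
(d_0-m)\sum_ip_i\ln\frac{r_0}{r_i}&\le1+\ln\bigl(C_\mu r_0^{d_0}\bigr).\label{part2}
\end{align}
\end{lemma}

{\bf Proof.} Put $\mu_1=\mu$. If $\mu_i$ has total mass $t_i>0$, choose a ball
$B_i=B(c_i,r_i)$ maximizing $\mu_i(B(c,r))r^{-m}$ over $c$ and $0<r\le r_0$. The
maximum exists: this function is upper semicontinuous, vanishes for large
$|c|$, and tends to zero uniformly as $r\to0$. Let
$E_i=B_i\setminus\bigcup_{j<i}B_j$, and let $\mu_{i+1}$ be the restriction of
$\mu_i$ to the complement of $B_i$.

By maximality, $\mu(\cdot\,|\,E_i)$ is $m$-spread in $B_i$. Comparison with the
initial ball gives
$$
t_i(r_i/r_0)^m\le p_i\le C_\mu r_i^{d_0}.
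$$
If the construction does not terminate, then $t_i\to0$, since otherwise $r_i$
and $p_i$ would be bounded away from zero. Take logarithms in the last display
and use $p_i=t_i-t_{i+1}$, which implies
$\sum p_i\ln(1/t_i)\le\int_0^1\ln(1/t)\,{\rm d}t=1$. This proves both
inequalities. \hfill$\square$

\begin{lemma}\label{L3}
Let the law of $v$ be $m$-spread in $B(0,1)$.
\begin{enumerate}
\item If $V$ is a linear subspace of dimension at most $L$, $1\le L\le m/4$, then
$$
\Ex\,\dist(v,V)^{-m/2}\le3\,(25m/L)^{L/2}.
$$
\item If $X$ is a standard Gaussian $k\times d$ matrix independent of $v$, and
$k\le m/64$, then
$$
\KL\bigl({\cal L}(X,Xv)\,\big\|\,{\cal L}(X)\otimes{\cal N}(0,\JJ)\bigr)
\le8k\sqrt{k/m}+2.
$$
\end{enumerate}
\end{lemma}

{\bf Proof.} Let $t\le1$ and $h=\sqrt{L/m}$. The unit ball of $V$ has a
$th$-net with at most $(3/(th))^L$ points. If $\dist(v,V)\le t$, then $v$ lies
within $t\sqrt{1+h^2}$ of this net. Hence
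$$
\Pb\bigl(\dist(v,V)\le t\bigr)\le\Bigl(\frac3{th}\Bigr)^Lt^m(1+h^2)^{m/2}
\le(25m/L)^{L/2}\,t^{3m/4}.
$$
Integration gives the first assertion.

Let $v'$ be an independent copy of $v$ and let $\phi$ be the standard normal
density. Denote by $f_{v,v'}$ the density of $(X_1^*v,X_1^*v')$ given $v,v'$,
where $X_1^*$ is a row of $X$. By Jensen's inequality the divergence is at most
the logarithm of the second moment of the likelihood ratio, that is, of
$$
\Ex\left(\int\frac{f_{v,v'}(a,a)}{\phi(a)}\,{\rm d}a\right)^k.
$$
Conditioning on $X_1^*(v-v')=0$ shows that the integral equals
$|v-v'|^{-1}(1-l^2)^{-1/2}$, where $l$ is the distance from the origin to the
line through $v$ and $v'$. Both points lie in the unit ball, so
$1-l^2\ge|v-v'|^2/4$. Thus the divergence is at most
$\ln\Ex(2/|v-v'|^2)^k$.

To justify the use of densities, replace $Xv$ by $\sqrt{1-t^2}\,Xv+tZ$. In the
computation this replaces $v,v'$ by linearly independent vectors of norm at
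most one, at distance at least $\sqrt{1-t^2}\,|v-v'|$. Then let $t\to0$ and use
the lower semicontinuity of $\KL$.

Now put $h=8\sqrt{k/m}\le1$. For $0<t<1$, the inequality $v^*v'\ge t$ implies
$v\in B(tv',\sqrt{1-t^2})$. Therefore each of the events
$$
|v|^2\le1-h/4,\qquad|v'|^2\le1-h/4,\qquad v^*v'\ge h/4
$$
has probability at most $e^{-h^2m/32}=e^{-2k}$. Outside these events
$|v-v'|^2\ge2-h$. Also $\Pb(|v-v'|\le t)\le t^m$, so $\Ex|v-v'|^{-4k}\le2$. By
the Cauchy--Schwarz inequality,
$$
\Ex\bigl(2/|v-v'|^2\bigr)^k\le(1-h/2)^{-k}+\sqrt6\,2^ke^{-k}\le4e^{hk}.
$$
This proves the second assertion. \hfill$\square$

\medskip
Given some data, we call $\vartheta_1,\ldots,\vartheta_L$ {\it posterior copies}
if they are drawn independently from the conditional law of $\vartheta$. Their
{\it total correlation} is the divergence of their joint law from the product
of their marginal laws. The first part of the next lemma is the chain rule
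argument familiar from pinning lemmas (see \cite{Mon08}).

\begin{lemma}\label{L4}
\begin{enumerate}
\item Let $D$ be a function of the data, and let $M$ be a randomized function
of the data with at most $2^s$ values. Let ${\cal C}$ be the expected
conditional total correlation of $L$ posterior copies given $D$. Then
$$
L\,I(\vartheta;M\,|\,D)\le s+{\cal C}.
$$
\item Let $\vartheta\sim\mu$ and let $u(\vartheta)$ be a unit vector. Let the
data be a matrix $G$ with $k$ rows whose law given $\vartheta$ has a density of
the form $\ell(\vartheta,Gu(\vartheta))$ with respect to the standard Gaussian
law. For posterior copies put
$$
U=\bigl(u(\vartheta_1),\ldots,u(\vartheta_L)\bigr),\qquad\Gamma=U^*U,\qquad{\sf B}=GU.
$$
If $\Gamma$ is invertible $\mu^{\otimes L}$-a.s., then the total correlation is
at most
$$
\Ex\Bigl[-\frac k2\ln\det\Gamma+\frac12\tr{\sf B}\,\Pi\,{\sf B}^*\Bigr],
$$
where $\Pi$ is the positive part of the symmetric matrix $\JJ-\Gamma^{-1}$.
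\end{enumerate}
\end{lemma}

{\bf Proof.} Draw $M$ independently of the copies given the data. Then each
$(\vartheta_l,D,M)$ has the law of $(\vartheta,D,M)$, and
$$
\sum_lI(\vartheta_l;M\,|\,D)\le\sum_lI(\vartheta_l;M,\vartheta_1,\ldots,\vartheta_{l-1}\,|\,D)
={\cal C}+I(\vartheta_1,\ldots,\vartheta_L;M\,|\,D).
$$
The last term is at most $H(M)\le s$.

For the second part, let ${\sf N}$ be the standard Gaussian law of a matrix and
$f(G)=\int\ell(\vartheta,Gu(\vartheta))\,\mu({\rm d}\vartheta)$. Put
$$
{\sf M}={\sf N}({\rm d}G)\prod_l\ell\bigl(\vartheta_l,Gu(\vartheta_l)\bigr)\,\mu({\rm d}\vartheta_l).
$$
The joint law of $G$ and the copies is $f^{1-L}{\sf M}$. Under ${\sf N}$, for
fixed $U$, the rows of ${\sf B}$ are independent ${\cal N}(0,\Gamma)$ vectors.
Denote their joint density by $\phi_\Gamma$. Integrating out $G$, we see that
$(\phi_\JJ/\phi_\Gamma)({\sf B})\,{\sf M}$ is a probability measure under which
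the copies have the law $\mu^{\otimes L}$. By the data processing inequality,
the total correlation is at most
$$
\Ex\ln\frac{\phi_\Gamma({\sf B})}{\phi_\JJ({\sf B})}-(L-1)\,\Ex\ln f(G).
$$
Here $\Ex\ln f(G)=\KL({\cal L}(G)\|{\sf N})\ge0$. The first logarithm equals
$-\frac k2\ln\det\Gamma+\frac12\tr{\sf B}(\JJ-\Gamma^{-1}){\sf B}^*$, and the
claim follows. \hfill$\square$

\section{Main result}

We first study a single block of observations and then join the blocks. For
$\varepsilon>0$ put $\KK_\varepsilon(\cdot\,|\,z)=\Ex\,\KK(\cdot\,|\,z+\varepsilon\zeta)$.
These measures are equivalent for different $z$, and their divergence at two
points $z,z'$ is at most $(z-z')^2/(2\varepsilon^2)$. The smoothing serves only
to provide densities and finite informations. All our estimates are uniform in
$\varepsilon$.

\subsection{One step}

\begin{proposition}\label{P1}
For every $\eta>0$ there is $\delta_0>0$ with the following property. Let
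$0<\kappa<1$, $0<\delta\le\delta_0\kappa$, $m=\kappa d$, $k=\lfloor\delta d\rfloor$
and $s=o(d^2)$. Let the law $\mu$ of $\vartheta$ be $m$-spread in $B(c,r)$. Let
$M$ be a randomized function, with at most $2^s$ values, of $k$ observations
\eqref{model} with kernel $\KK_\varepsilon$. Then the following holds for all
$d$ larger than a number depending only on $\eta,\kappa,\delta$ and the sequence
$s$.
\begin{enumerate}
\item $I(\vartheta;M)\le(\frac12+\eta)k$.
\item There are a number $\beta$ with
$\beta^2\le\Psi(|c|,\sqrt{r^2+\varepsilon^2})$ and a randomized function
$\tilde M$ of the vector $\beta\sqrt k\,\vartheta/r+Z$ such that
$$
\KL\bigl({\cal L}(\vartheta,M)\,\big\|\,{\cal L}(\vartheta,\tilde M)\bigr)\le\eta k.
$$
\end{enumerate}
\end{proposition}

{\bf Proof.} We prove the assertions with $11\eta$ in place of $\eta$. All
$o(\cdot)$ terms below are uniform in $\mu,c,r,\varepsilon$ and $M$. We may
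assume $s\ge1$ and $\delta_0\le1/64$. Put $L=\lceil\sqrt s\,\rceil=o(d)$.

Let $\hat c$ be a unit vector with $c=|c|\hat c$, and write
$$
v=\frac{\vartheta-c}r=\sigma u+\tau\hat c,\qquad u\perp\hat c,\quad|u|=1,\quad
\sigma=\dist(v,\RR\hat c).
$$
The bound in the first part of Lemma \ref{L3} is $e^{o(d)}$. By Jensen's
inequality and $\sigma^2+\tau^2\le1$,
\begin{equation}\label{sigma}
\Ex\ln(1/\sigma)=o(1),\qquad\Ex|u-v|^2\le2\,\Ex(1-\sigma)=o(1).
\end{equation}

{\it The one-step statistic.} Put $g_i=X_i^*\hat c$ and $a_i=X_i^*v$ for
$1\le i\le k$, so that $Y_i\sim\KK_\varepsilon(\cdot\,|\,|c|g_i+ra_i)$. Let $\Rb$
be the law of $(X_i,a_i,Y_i)_{1\le i\le k}$ obtained by making the $a_i$
independent standard normal variables, independent of the $X_i$, and keeping
this rule for the $Y_i$.

Choose $A$ with $\Ex(|\zeta|-A)_+^2\le\eta$, and let $\chi$ be the projection of
$\RR$ onto $[-A,A]$. Define
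$$
\bar a_0=\sqrt{\eta k},\qquad\bar a_i=\Ex_\Rb[\chi(a_i)\,|\,g_i,Y_i],\quad1\le i\le k,
\qquad{\bf e}=\bar a/|\bar a|\in\RR^{k+1}.
$$
Add to the data an independent standard Gaussian vector $X_0$, without a
response, and put $g_0=X_0^*\hat c$. Let $\XX$ be the matrix with rows
$X_0^*,\ldots,X_k^*$. Let $\Delta$ be the projection of $\XX^*{\bf e}$ onto
$\hat c^\perp$. Our statistic is
$$
D=(g,Y,\Delta),\qquad g=(g_0,\ldots,g_k),\quad Y=(Y_1,\ldots,Y_k).
$$

{\it The statistic $D$ is almost a Gaussian observation.} Given
$(\vartheta,g,a,Y)$, the vector $\Delta$ is Gaussian in $\hat c^\perp$. Its part
orthogonal to $u$ is standard. Its coordinate along $u$ is independent of that
part and has
$$
\hbox{mean}\quad S=\sum_{i=1}^k{\bf e}_iX_i^*u\qquad\hbox{and variance}\quad
{\bf e}_0^2\in\Bigl[\frac\eta{\eta+A^2},1\Bigr].
$$
Put
$$
\beta=\frac{\Ex_\Rb\,a_1\bar a_1}{\sqrt{\eta+\Ex_\Rb\,\bar a_1^2}}.
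$$
By the Cauchy--Schwarz inequality,
$$
\beta^2\le\Ex_\Rb\bigl(\Ex_\Rb[a_1\,|\,g_1,Y_1]\bigr)^2
=\frac{r^2}{r^2+\varepsilon^2}\,\Psi\bigl(|c|,\sqrt{r^2+\varepsilon^2}\bigr).
$$
Given $\vartheta$, the triples $(g_i,a_i,Y_i)$ are i.i.d., and the divergence of
their law from their law under $\Rb$ is
$$
\tfrac12\bigl(|v|^2-1-\ln\sigma^2\bigr)\le\ln(1/\sigma).
$$
Since $|\bar a_i|\le A$ for $i\ge1$, \eqref{sigma} and Chebyshev's inequality
show that $S/\sqrt k-\beta\sigma\to0$ in probability. The convergence holds in
$L^2$ as well, because $S^2\le\sum_{i=1}^k(X_i^*u)^2$, which is a $\chi_k^2$
variable.

Let $\Qb_\beta$ be the following law of $(\vartheta,D)$. We take
$\vartheta\sim\mu$. The pair $(g,Y)$ is independent of $(\vartheta,Z)$ and is
distributed as under $\Rb$, with $g_0$ an independent standard normal variable.
The vector $\Delta$ is the projection of $\beta\sqrt k\,\vartheta/r+Z$ onto
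$\hat c^\perp$, so its mean is $\beta\sqrt k\,\sigma u$. Apply the chain rule to
$(g,a,Y,\Delta)$ and then discard $a$. We get
\begin{equation}\label{gauss}
\KL\bigl({\cal L}(\vartheta,D)\|\Qb_\beta\bigr)\le k\,\Ex\ln\frac1\sigma
+\frac12\Ex\bigl(S-\beta\sqrt k\,\sigma\bigr)^2+\Ex\ln\frac1{{\bf e}_0}=o(d).
\end{equation}
The inequality in \eqref{gauss} also holds with $0$ in place of $\beta$. Under
$\Qb_0$ the statistic $D$ is independent of $\vartheta$, and $\Ex S^2\le k$.
Therefore
\begin{equation}\label{half}
I(\vartheta;D)\le k/2+o(d).
\end{equation}

It remains to prove that
\begin{equation}\label{suff}
I(\vartheta;M\,|\,D)\le10\eta k.
\end{equation}
Indeed, \eqref{half} and \eqref{suff} give the first assertion. For the second,
generate $D$ according to $\Qb_\beta$ and draw $\tilde M$ from
${\cal L}(M\,|\,D)$. By the chain rule, the divergence is at most the sum of the
left-hand sides of \eqref{gauss} and \eqref{suff}.

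{\it Posterior copies are almost orthogonal.} Let
$\vartheta_1,\ldots,\vartheta_L$ be posterior copies given $(\XX,Y)$, with the
corresponding vectors $u_l,v_l$. Let $\Gamma$ be the Gram matrix of the $u_l$,
put $\Lambda=-\Ex\ln\det\Gamma$, and let ${\cal C}$ be as in Lemma \ref{L4}.

Let the columns of the $(k+1)\times k$ matrix ${\sf E}$ be an orthonormal basis
of ${\bf e}^\perp$, chosen measurably in $(g,Y)$. Let $G$ be the restriction of
${\sf E}^*\XX$ to $\hat c^\perp$. The data $(\XX,Y)$ are equivalent to $(D,G)$.

Consider the reference law under which $\XX$ is standard Gaussian and the
$Y_i$ are drawn from $\KK_\varepsilon(\cdot\,|\,0)$ independently of $\XX$. Under
this law $G$ is standard Gaussian and independent of $D$. The true law given
$\vartheta$ has a density with respect to it which depends only on $Y$ and
$$
\XX\vartheta=(\hat c^*\vartheta)\,g+r\sigma\bigl({\bf e}\,\Delta^*u+{\sf E}\,Gu\bigr).
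$$
Thus, given $(D,\vartheta)$, the density of $G$ depends on $G$ only through
$Gu$. Moreover ${\cal L}(\vartheta\,|\,D)\ll\mu$, and $\Gamma$ is invertible
$\mu^{\otimes L}$-a.s.\ by Lemma \ref{L3}. So the second part of Lemma \ref{L4}
applies conditionally on $D$ and gives
\begin{equation}\label{tc}
{\cal C}\le\frac k2\,\Lambda+\frac12\,\Ex\tr{\sf B}\,\Pi\,{\sf B}^*,\qquad
{\sf B}={\sf E}^*(\XX u_1,\ldots,\XX u_L).
\end{equation}
Each pair $(\XX,\vartheta_l)$ has the law of $(\XX,\vartheta)$, and
$0\le\Pi\le\JJ$. In particular,
${\cal C}\le\frac k2\Lambda+\frac12(k+1)L$.

Let $V_l$ be the span of $\hat c,v_1,\ldots,v_{l-1}$. Then
$\det\Gamma\ge\prod_l\dist(v_l,V_l)^2$, and Lemma \ref{L3} yields
$\int(\det\Gamma)^{-m/4}\,{\rm d}\mu^{\otimes L}\le e^{L\,o(d)}$. By the
variational inequality for the divergence,
$$
\frac m4\,\Lambda\le\KL\bigl({\cal L}(\vartheta_1,\ldots,\vartheta_L)\,\big\|\,\mu^{\otimes L}\bigr)+L\,o(d).
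$$
By convexity, this divergence is at most $L\,I(\vartheta;\XX,Y)<\infty$, so
$\Lambda$ is finite. Conditioning on $D$ instead, we see that it is also at most
${\cal C}+L\,I(\vartheta;D)$. Together with \eqref{half} this gives
$\frac m4\Lambda\le\frac k2\Lambda+L(k+o(d))$. Hence, for large $d$,
\begin{equation}\label{lam}
\Lambda\le5Lk/m.
\end{equation}
If $\lambda_l$ are the eigenvalues of $\Gamma$, then $\sum\lambda_l=L$, and so
$-\ln\det\Gamma=\sum(\lambda_l-1-\ln\lambda_l)$. Each term is nonnegative, and
it is at least $\frac12(1-1/\lambda_l)^2$ when $\lambda_l\ge1$. Therefore the
Frobenius norm of $\Pi$ satisfies
\begin{equation}\label{pi}
\Ex\|\Pi\|_F^2\le2\Lambda.
\end{equation}

{\it The trace term.} By the second part of Lemma \ref{L3} and the chain rule,
$$
\Ex\,\KL\Bigl({\cal L}(a\,|\,\XX,Y)\,\Big\|\,\bigotimes_{i=1}^k\Rb(a_i\in\cdot\,|\,g_i,Y_i)\Bigr)
\le8k\sqrt{k/m}+2.
$$
Marton's inequality \cite{Mar86} states that a law at divergence $x$ from a
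product of $k$ laws can be coupled with that product so that the expected
number of different coordinates is at most $\sqrt{kx/2}$. Apply it given the
data, independently for each $l$, to the vectors $a^l=(X_i^*v_l)_{1\le i\le k}$.
We obtain vectors $\tilde a^l$ whose $kL$ coordinates are independent given the
data, with $\tilde a_i^l\sim\Rb(a_i\in\cdot\,|\,g_i,Y_i)$. If $\delta_0$ is small
enough, depending only on $\eta$, then for large $d$
$$
\Ex\sum_{i=1}^k\bigl(\chi(a_i^l)-\chi(\tilde a_i^l)\bigr)^2\le\eta k.
$$

Let $\Omega$ be the $(k+1)\times L$ matrix whose row $0$ vanishes and whose other
entries are $\chi(\tilde a_i^l)-\bar a_i$. Given the data, these entries are
independent, centered and bounded by $2A$. As $L\le k$ for large $d$,
\begin{equation}\label{om}
\Ex\|\Omega^*\Omega\|_F^2\le16A^4(Lk^2+L^2k)\le32A^4Lk^2.
\end{equation}
Write the matrix with columns $\XX u_l-\bar a$ as $\Omega+\Omega'$. The entries of
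$\Omega'$ in row $0$ have second moment $1+\eta k$. Its other entries are
$$
X_i^*(u_l-v_l)+\bigl(a_i^l-\chi(a_i^l)\bigr)+\bigl(\chi(a_i^l)-\chi(\tilde a_i^l)\bigr).
$$
By \eqref{sigma} and the choices of $A$ and $\delta_0$, we have
$\Ex\|\Omega'\|_F^2\le L(7\eta k+o(d))$.

Since ${\sf E}^*\bar a=0$, we have ${\sf B}={\sf E}^*(\Omega+\Omega')$. This is
where conditioning on the one-step statistic is used: it removes the common
mean $\bar a$ of the columns. Consequently,
$$
\tfrac12\tr{\sf B}\,\Pi\,{\sf B}^*\le\|\Omega'\|_F^2+\|\Pi\|_F\,\|\Omega^*\Omega\|_F.
$$
Combining \eqref{tc}--\eqref{om}, we obtain
$$
\frac{\cal C}{kL}\le\frac{5k}{2m}+7\eta+o(1)+8A^2\sqrt{\frac{5k}m}\le9\eta
$$
for small $\delta_0$ and large $d$. Finally $s/L=o(d)$, so the first part of
Lemma \ref{L4} proves \eqref{suff}. \hfill$\square$

\subsection{Lower bounds}

Our first bound holds for all sample sizes, and its constant does not depend
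on the model.

\begin{theorem}\label{T1}
Let condition ${\cal A}$ hold and $s=o(d^2)$. For every $\nu>0$ and all
sufficiently large $d$, every on-line procedure with memory $s$ satisfies
$$
I(\vartheta;M_n)\le\Bigl(\frac12+\nu\Bigr)n+\nu d\qquad\hbox{for all }n\ge1.
$$
\end{theorem}

{\bf Proof.} We begin with two reductions. Let $\pi$ be the prior and
$d_0=\lceil pd/2\rceil$. Consider the event that $|\vartheta|\le2$ and at least
$d_0$ coordinates were drawn from $\mu'$. Its probability is $1-O(1/d)$. Let
$\pi_0$ be the law of $\vartheta$ given this event. Projecting a ball onto $d_0$
such coordinates and bounding its volume, we find
\begin{equation}\label{ball}
\pi_0\bigl(B(c,r)\bigr)\le(A_0r)^{d_0}
\end{equation}
with a constant $A_0\ge1$. The information $I(\vartheta;M_n)$ under $\pi$
exceeds that under $\pi_0$ by at most $\ln2+O(s/d)=o(d)$. So we may use the
prior $\pi_0$.

Next, given $\vartheta$ and the $X_j$, the transition probabilities of the
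memory are the functions
$$
(x,z)\mapsto\int q_j(M'\,|\,M,x,y)\,\KK({\rm d}y\,|\,z)
$$
evaluated at $(X_j,\vartheta^*X_j)$. Replacing $\KK$ by $\KK_\varepsilon$
mollifies these functions in $z$, and the mollifications converge almost
everywhere as $\varepsilon\to0$. Under $\pi_0$, each pair $(X_j,\vartheta^*X_j)$
has a Lebesgue density. Hence, for fixed $d$, $n$ and procedure, the law of
$(\vartheta,M_n)$ converges in total variation. The mutual information
converges too, because $M_n$ takes finitely many values. We may therefore use
$\KK_\varepsilon$, with $\varepsilon\le1/d$ so small that both change by at most
$1/d$.

Fix $\eta\in(0,1)$, $0<\kappa\le p/4$ and $0<\delta\le\min(1,\delta_0\kappa)$,
where $\delta_0$ comes from Proposition \ref{P1}. Put $m=\kappa d$,
$k=\lfloor\delta d\rfloor$ and $N=\lceil n/k\rceil$. Keep the memory constant
after time $n$, and divide time into $N$ blocks of length $k$.

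We define a transcript
$$
T_j=(\lambda_1,M_k,\lambda_2,M_{2k},\ldots,\lambda_j,M_{jk})
$$
by induction. The transcript $T_0$ is empty, and $c_0=0$, $r_0=2$. Suppose that
the posterior given $T_{j-1}=t$ is carried by $B(c_{j-1},r_{j-1})$. By
\eqref{ball}, it satisfies the assumption of Lemma \ref{L2} with
$C_\mu=A_0^{d_0}/\Pb(T_{j-1}=t)$. Let $\lambda_j$ be the index of the cell of the
resulting partition which contains $\vartheta$, and let $B(c_j,r_j)$ be its
ball. The labels $\lambda_j$ are used only in the analysis and are not shown to
the procedure.

By \eqref{part1}, \eqref{part2} and induction, all $H(T_j)$ and
$\Ex\ln(2/r_j)$ are finite. The bounds \eqref{part1} telescope. With
$R=\Ex\ln(2/r_N)$ they give
\begin{equation}\label{labels}
\sum_{j=1}^NH(\lambda_j\,|\,T_{j-1})\le N+mR.
\end{equation}

Given $(T_{j-1},\lambda_j)$, the law of $\vartheta$ is $m$-spread in
$B(c_j,r_j)$. The observations of block $j$ still follow the model, and $M_{jk}$
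is a randomized function of them. Thus Proposition \ref{P1} and \eqref{labels}
give the upper bound in
\begin{equation}\label{both}
d_0\bigl(R-\ln(2A_0)\bigr)\le I(\vartheta;T_N)\le N+mR+N\Bigl(\frac12+\eta\Bigr)k.
\end{equation}
The lower bound follows from \eqref{ball}, because the posterior given $T_N$ is
carried by a ball of radius $r_N$. Eliminating $R$, we get
$$
\Bigl(1-\frac{2\kappa}p\Bigr)I(\vartheta;T_N)\le\kappa d\ln(2A_0)
+\Bigl(\frac12+\eta+\frac1k\Bigr)(n+k).
$$
Since $M_n$ is a part of $T_N$, and $\eta,\kappa,\delta$ can be taken arbitrarily
small, the theorem follows. \hfill$\square$

\medskip
We now come to the exact bound. Recall that $\rho_\alpha$ is defined in
\eqref{ode}.

\begin{theorem}\label{T2}
Let condition ${\cal A}$ hold, $s=o(d^2)$, $\alpha>0$ and
$n=\lfloor\alpha d\rfloor$. Then for every $\nu>0$
$$
\lim_{d\to\infty}\sup\Pb\bigl(|\bar\vartheta_n-\vartheta|^2\le\rho_\alpha-\nu\bigr)=0,
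$$
where the supremum is over all on-line procedures with memory $s$.
\end{theorem}

{\bf Proof.} We keep the reductions and the transcript of the preceding proof.
The reductions change probabilities by $o(1)$. By \eqref{both} we have $R\le C$
for large $d$, where $C$ depends only on $\alpha$ and the law of $\xi$.

For $h\in(0,1)$ let $\tilde\gamma$ solve $\tilde\gamma'=F(\tilde\gamma)+h$,
$\tilde\gamma_0=0$, and put $\tilde\rho_t=\mm(\tilde\gamma_t)$. By Lemma
\ref{L1} we can fix $h$ so small that
\begin{equation}\label{hh}
\tilde\rho_{\alpha+h}-h\ge\rho_\alpha-\nu.
\end{equation}
There is $\nu_1\in(0,h)$ such that, for $t\le\alpha+h$ and large $d$, the
conditions
\begin{equation}\label{reg}
r^2\ge\tilde\rho_t-\nu_1,\qquad\bigl||c|^2+r^2-1\bigr|\le\nu_1
\end{equation}
imply
\begin{equation}\label{snr}
r^{-2}\,\Psi\bigl(|c|,\sqrt{r^2+\varepsilon^2}\bigr)\le F(\tilde\gamma_t)+h.
\end{equation}
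Indeed, let $\rho$ be the point of $[\tilde\rho_t,1]$ nearest to $r^2$. Then
$|r^2-\rho|\le\nu_1$ and $\bigl||c|^2-(1-\rho)\bigr|\le2\nu_1$. By uniform
continuity of $\Psi$ on compact sets, the left-hand side of \eqref{snr} is at
most $\II(\rho)+h$ for small $\nu_1$. Finally, $\II(\rho)\le\II(\tilde\rho_t)$.
Note that $h$ and $\nu_1$ do not depend on $\eta,\kappa,\delta$.

Take $\delta\le h$ and put $t_j=jk/d$, so that $t_N\le\alpha+h$. Call the label
$\lambda_j$ {\it regular} if $(c_j,r_j)$ satisfies \eqref{reg} with $t=t_{j-1}$.
Let $T^\circ$ be the transcript stopped just after its first irregular label,
if there is one.

We construct a second law $\Qb$ of $(\vartheta,T^\circ)$. Under $\Qb$ we take
$\vartheta\sim\pi$ and generate
$$
U_j=\sqrt{d\,(\tilde\gamma_{t_j}-\tilde\gamma_{t_{j-1}})}\;\vartheta+Z_j,
\qquad1\le j\le N,
$$
with independent standard Gaussian $Z_j$. At step $j$ we draw $\lambda_j$ from
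its true conditional law given $T_{j-1}$, without looking at $\vartheta$. If it
is irregular, we stop. Otherwise let $\beta$ be the number which Proposition
\ref{P1} assigns to the current posterior and block. By \eqref{snr} and the
monotonicity of $F$,
$$
\beta^2k/r_j^2\le k\bigl(F(\tilde\gamma_{t_{j-1}})+h\bigr)
\le d\,(\tilde\gamma_{t_j}-\tilde\gamma_{t_{j-1}}).
$$
So the vector $\beta\sqrt k\,\vartheta/r_j+Z$ can be produced from $U_j$ by
scaling and adding noise. We take the corresponding $\tilde M$ as $M_{jk}$. We
also stop if a transcript of true probability zero appears.

By the chain rule, \eqref{labels} and Proposition \ref{P1}, for large $d$
\begin{equation}\label{imit}
\KL\bigl({\cal L}(\vartheta,T^\circ)\|\Qb\bigr)\le\KL(\pi_0\|\pi)+N+mR+N\eta k
\le C(\kappa+\eta)d.
\end{equation}
Here $C$ depends only on $\alpha$ and the law of $\xi$.

Let ${\cal E}$ be the event that either
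$|c_j-\vartheta|^2\le\tilde\rho_{t_{j-1}}-\nu_1$ for some label in $T^\circ$, or
the transcript is complete and
$|\bar\vartheta_n-\vartheta|^2\le\tilde\rho_{t_N}-\nu_1$. Under $\Qb$, the center
$c_j$ is a randomized function of $U_1,\ldots,U_{j-1}$, and $\bar\vartheta_n$ is a
randomized function of $U_1,\ldots,U_N$. By sufficiency, $U_1,\ldots,U_j$ are
equivalent to one observation $\sqrt{d\tilde\gamma_{t_j}}\,\vartheta+Z$. Lemma
\ref{L1} therefore gives $\Qb({\cal E})\le(N+1)e^{-c_*d}$, with $c_*$
independent of $\eta,\kappa,\delta$. As $N$ is bounded, \eqref{imit} implies
$$
\Pb({\cal E})\le\frac{C(\kappa+\eta)d+\ln2}{\ln(1/\Qb({\cal E}))}
\le\frac{C(\kappa+\eta)}{c_*}+o(1).
$$

It remains to deal with irregular labels under the true law. There
$\vartheta\in B(c_j,r_j)$. So if a label of $T^\circ$ violates the first
condition in \eqref{reg}, then ${\cal E}$ occurs. For the second condition, put
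$v=(\vartheta-c_j)/r_j$ and write
$$
|\vartheta|^2=|c_j|^2+2r_jc_j^*v+r_j^2|v|^2.
$$
We have $r_j\le2$ and $|c_j|\le4$. In probability, $|\vartheta|\to1$, and
$|v|\to1$ and $c_j^*v\to0$ by \eqref{sigma}. Hence the second condition holds
for all $j\le N$ with probability tending to one. Using \eqref{hh}, we conclude
that
$$
\Pb\bigl(|\bar\vartheta_n-\vartheta|^2\le\rho_\alpha-\nu\bigr)
\le\frac{C(\kappa+\eta)}{c_*}+o(1)
$$
uniformly over procedures. Letting $\kappa,\eta\to0$ completes the proof.
\hfill$\square$

\subsection{Multi-step estimator-process}

Suppose that we have a preliminary estimator $c$ with squared error $\rho$. Let
$p_\rho(y|w)$ be the density of the smoothed family. The one-step estimator
based on the next $k$ observations is
$$
c+\frac1{k\,\II(\rho)}\sum_iX_i\,\partial_w\ln p_\rho(Y_i\,|\,c^*X_i).
$$
This is Le Cam's formula, with the error of $c$ included in the model as
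additional noise. It behaves like $\vartheta+(k\,\II(\rho))^{-1/2}Z$. We combine
these estimators over successive blocks with weights $k\,\II(\rho)$, and apply
the scalar posterior mean to each coordinate to get the next preliminary
estimator. In the proof the score is replaced by a bounded approximation, and
the posterior mean by a Lipschitz one.

\begin{theorem}\label{T3}
Let condition ${\cal A}$ hold and $\alpha>0$. There is an on-line procedure with
memory $O(d\ln d)$ whose estimator-process $\vartheta^\star$ satisfies
$$
\sup_{0\le t\le\alpha}\Bigl|\,|\vartheta^\star_{\lfloor td\rfloor}-\vartheta|^2-\rho_t\Bigr|
\longrightarrow0\qquad\hbox{in probability}.
$$
\end{theorem}

{\bf Proof.} Fix $\delta,h>0$ and use blocks of length $k=\lfloor\delta d\rfloor$.
We construct numbers $\gamma^{(j)}$ and vectors $U_j$, computed from the first
$j$ blocks, such that
\begin{equation}\label{ind}
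U_j=\gamma^{(j)}\sqrt d\,\vartheta+\sqrt{\gamma^{(j)}}\,Z_j+o(\sqrt d).
\end{equation}
Here $Z_j$ is standard Gaussian and independent of $\vartheta$, and remainders
are understood in norm and in probability. We start from $\gamma^{(0)}=0$ and
$U_0=0$.

Suppose that \eqref{ind} holds. Choose a Lipschitz function $f_j$ for which
$\hat\xi=f_j(\gamma^{(j)}\xi+\sqrt{\gamma^{(j)}}\,\zeta)$ satisfies
$$
\rho^{(j)}:=\Ex(\xi-\hat\xi)^2\le\mm(\gamma^{(j)})+h,\qquad\Ex(\xi-\hat\xi)\hat\xi=0.
$$
The second property is obtained by multiplying $f_j$ by a constant. If
$\hat\xi=0$ a.s., we take $f_j=0$. During block $j+1$ the estimator is
$c_j=d^{-1/2}f_j(U_j)$, with $f_j$ applied to each coordinate. By the law of
large numbers,
\begin{equation}\label{gram}
|c_j|^2\to1-\rho^{(j)},\qquad c_j^*(\vartheta-c_j)\to0,\qquad
|\vartheta-c_j|^2\to\rho^{(j)}>0.
\end{equation}

Let $w\sim{\cal N}(0,1-\rho^{(j)})$ and
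$Y\sim\KK(\cdot\,|\,w+\sqrt{\rho^{(j)}}\,\zeta)$. Choose a bounded function
$\varphi_j=\varphi_j(w,Y)$ with
$$
\Ex\varphi_j^2=1,\quad\Ex w\varphi_j=0,\quad\Ex\zeta\varphi_j\ge0,\quad
\II_j:=\frac{(\Ex\zeta\varphi_j)^2}{\rho^{(j)}}\ge\II(\rho^{(j)})-h.
$$
To obtain it, truncate $\Ex[\zeta\,|\,w,Y]$, which is uncorrelated with $w$,
subtract a small multiple of $\tanh w$, and normalize. If $\II(\rho^{(j)})=0$,
take $\varphi_j=1$. In all cases $\II_j\le\II(\rho^{(j)})$. Over block $j+1$ we
accumulate
$$
\Delta_j=k^{-1/2}\sum_iX_i\,\varphi_j(c_j^*X_i,Y_i).
$$

Condition on $\vartheta$ and the past. The parts of the $X_i$ orthogonal to
$\vartheta$ and $c_j$ are independent of the weights $\varphi_j(c_j^*X_i,Y_i)$.
By \eqref{gram}, the law of $(c_j^*X_i,\vartheta^*X_i)$ converges in total
variation to that of $(w,w+\sqrt{\rho^{(j)}}\,\zeta)$. So the mean square of the
weights tends to one, and the projection of $\Delta_j$ onto the span of
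$\vartheta$ and $c_j$ is $\sqrt{k\II_j}\,(\vartheta-c_j)+o(\sqrt d)$. Thus
$$
\Delta_j+\sqrt{k\II_j}\,c_j=\sqrt{k\II_j}\,\vartheta+Z+o(\sqrt d),
$$
with $Z$ independent of $\vartheta$ and the past. Now \eqref{ind} holds for $j+1$
if we set
$$
U_{j+1}=U_j+\sqrt{\delta\II_j}\,\bigl(\Delta_j+\sqrt{k\II_j}\,c_j\bigr),\qquad
\gamma^{(j+1)}=\gamma^{(j)}+\delta\II_j.
$$

Only $U_j$ and the current partial sum have to be stored. After every
observation we round their coordinates to multiples of $d^{-2}$ in
$[-d^2,d^2]$. This does not affect \eqref{ind} and requires at most $Cd\ln d$
bits, with an absolute constant $C$.

As $h\to0$, the numbers $\gamma^{(j)}$ tend to the Euler scheme for \eqref{ode}
with step $\delta$. As $\delta\to0$, this scheme converges to $\gamma_t$
uniformly on $[0,\alpha]$. By \eqref{gram}, the theorem follows if we let $h$
and $\delta$ tend to zero with $d$ along a suitable diagonal sequence.
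\hfill$\square$

\subsection{Examples}

We take $\xi\sim{\cal N}(0,1)$. Then $\mm(\gamma)=1/(1+\gamma)$, and \eqref{ode}
becomes
$$
\frac{{\rm d}\rho_t}{{\rm d}t}=-\rho_t^2\,\II(\rho_t),\qquad\rho_0=1.
$$
Here the functions $f_j$ can be taken linear, and the proof of Theorem \ref{T3}
then uses only $|\vartheta|\to1$. So $\rho_t$ is also the asymptotic minimax
error, in probability, over the shell $\bigl||\vartheta|-1\bigr|\le d^{-1/4}$.

\medskip
{\it Linear regression.} Let $Y_j=\vartheta^*X_j+\sigma\zeta_j$, $\sigma\ge0$. Then
$\II(\rho)=1/(\rho+\sigma^2)$. The sample size needed on-line to reach the error
$\rho$ satisfies
$$
\frac nd\longrightarrow\sigma^2\Bigl(\frac1\rho-1\Bigr)+\ln\frac1\rho.
$$
For the posterior mean based on the whole sample, the Marchenko--Pastur law
gives the same formula with $1-\rho$ in place of $\ln(1/\rho)$. Therefore
subquadratic memory costs asymptotically $d\,(\ln(1/\rho)-1+\rho)$ additional
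observations, whatever the noise level.

Theorem \ref{T1} reaches beyond the proportional regime. The Gaussian
rate-distortion bound gives, uniformly in $n$,
$$
\Ex|\bar\vartheta_n-\vartheta|^2\ge e^{-2I(\vartheta;M_n)/d}
\ge\exp\Bigl\{-(1+o(1))\frac nd-o(1)\Bigr\}.
$$
For $\sigma=0$, the Kaczmarz recursion projects the current estimator onto the
hyperplane $\{x:x^*X_j=Y_j\}$. Started from zero, it has risk $(1-1/d)^n$. So no
procedure with memory $o(d^2)$ improves its exponent, and the constant $\frac12$
in Theorem \ref{T1} is sharp.

\medskip
{\it Binary responses.} Let $Y_j$ be the sign of $\vartheta^*X_j$, and let $\Phi$
be the normal distribution function. As $\rho\to0$,
$$
\II(\rho)\sim\frac{c_0}{\sqrt\rho},\qquad
c_0=\frac1{\sqrt{2\pi}}\int\frac{\phi(x)^2}{\Phi(x)\Phi(-x)}\,{\rm d}x.
$$
Hence $\sqrt{\rho_\alpha}\sim2/(c_0\alpha)$ as $\alpha\to\infty$. The least
probability of misclassifying a new observation is
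$\pi^{-1}\arcsin\sqrt{\rho_\alpha}\approx0.88/\alpha$. This is the value found in
\cite{KC92}, and it is twice the optimal off-line value \cite{OH91},
\cite{BKMMZ}. By Theorem \ref{T2}, no procedure with subquadratic memory avoids
this factor two.

\medskip
{\it Phase retrieval.} Suppose that $\Ex[z\,|\,Y]=0$ when $z\sim{\cal N}(0,1)$ and
$Y\sim\KK(\cdot\,|\,z)$, as for $Y_j=|\vartheta^*X_j|$. Then $\II(1)=0$ and
$\rho_t\equiv1$. Apply Theorem \ref{T2} to
$\pm x\,\bar\vartheta_n/|\bar\vartheta_n|$ with $x>0$ fixed. It shows that, for
every $\alpha$, the cosine of the angle between $\bar\vartheta_n$ and $\vartheta$
tends to zero in probability. In contrast, for $Y_j=|\vartheta^*X_j|$ a spectral
estimator based on a $d\times d$ matrix has nonvanishing correlation with
$\vartheta$ as soon as $\alpha>1/2$ \cite{MM19}.

\subsection{Discussions}

Under the conditions of \cite{BKMMZ}, the optimal off-line error is
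$\mm(\gamma)$ for a suitable root $\gamma$ of the first equation below. If
$F(0)>0$, the optimal on-line error is given by the second:
$$
\alpha=\frac\gamma{F(\gamma)},\qquad\qquad\alpha=\int_0^\gamma\frac{{\rm d}x}{F(x)}.
$$
Off-line, every observation is used with the final accuracy. On-line, it can
be used only with the accuracy available when it arrives. If
$0<\II(1)\le\II(0+)<\infty$, both equations give $\gamma\sim\alpha\,\II(0+)$ as
$\alpha\to\infty$. This agrees with the efficiency of one-step MLE-processes in
fixed dimension.

The assumption $s=o(d^2)$ cannot be replaced by $s=O(d^2)$. In noiseless linear
regression with $\alpha>1$, one can store every entry of the sample to a fixed
high precision and apply least squares. This uses $O(d^2)$ bits and makes the
error arbitrarily small, whereas $\rho_\alpha=e^{-\alpha}$.

Some continuity of the prior is also needed as long as $\KK$ is arbitrary. If
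$\xi=\pm1$, then a single exact value $\vartheta^*X_1$ determines $\vartheta$
almost surely.

Three cases are not covered by our results: memory $cd^2$ with fixed $c>0$,
several passes over the data, and dependent observations such as a single
trajectory of an ergodic diffusion. The second seems especially interesting,
since there the natural benchmark is the message passing algorithm which is
optimal among first order methods \cite{CMW20}.

\end{document}
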